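# Einstein hyperbolization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed connected smooth manifold of dimension at least 3 is the target of a degree one, stably tangential map from a closed Einstein manifold whose sectional curvatures are arbitrarily close to −1. Thus the metric in Ontaneda's Riemannian hyperbolization theorem can be taken to be Einstein.

## 1. Introduction

Call a metric *ε-pinched* if its sectional curvatures lie in $[-1-\varepsilon,-1]$.

**Previous results.** Ontaneda [O], building on Charney and Davis [CD], proved that every closed smooth manifold $M$ is the target of a map from a closed ε-pinched manifold of the same dimension which is onto in homology, has degree one in the orientable case, and preserves rational Pontryagin classes. Bustamante, Reyes and Riolo [BRR] showed that this map can be made stably tangential. Neither result gives an Einstein metric.

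Few closed negatively curved Einstein manifolds are known besides locally symmetric ones. Fine and Premoselli [FP] (dimension 4) and Hamenstädt and Jäckel [HJ] (all dimensions $\ge4$) found such metrics on certain Gromov–Thurston branched covers. These covers have zero rational Pontryagin classes (Ardanza, see [O]). The manifolds of [HJ] also carry ε-pinched metrics, but these are not their Einstein metrics. Guenancia and Hamenstädt [GH] found Kähler–Einstein examples, which cannot be better than quarter-pinched. (A 2003 preprint of Anderson [A] announced Einstein metrics on certain pinched manifolds. To my knowledge it was withdrawn, and [FP, HJ] treat that problem as open. It is not used here.)

**The new result.**

**Theorem 1.** *Let $M$ be a closed connected smooth manifold of dimension $n\ge3$, and let $\varepsilon>0$. There are a closed connected Riemannian $n$-manifold $N$ and a smooth map $f:N\to M$ such that:*

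1. *The metric of $N$ is **Einstein** and ε-pinched, and has injectivity radius at least $1/\varepsilon$.*
2. *$TN$ and $f^*TM$ are stably isomorphic.*
3. *$f$ has degree one, with twisted coefficients if $M$ is not orientable. Hence $f_*$ is onto in homology and $f^*$ is injective in cohomology, with any coefficients.*

This contains conclusions (i)–(iv) of Ontaneda's Main Theorem and their refinement in [BRR]. In dimension 2 the Einstein statement follows from uniformization. Our $N$ is a new construction, and we do not claim that the Charney–Davis manifolds themselves are Einstein.

**Corollary 2.** *Let $\varepsilon>0$.*

* *(a) Every oriented or unoriented cobordism class of dimension $\ge3$ contains a connected ε-pinched Einstein manifold. In particular, every integer is the signature of such a 4-manifold.*
* *(b) For every $n\ge4$ there is a closed ε-pinched Einstein $n$-manifold with nonzero rational first Pontryagin class. So no amount of pinching forces a negatively curved Einstein manifold to be homeomorphic to a real hyperbolic one.*
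* *(c) The cohomology ring of every finite connected complex embeds in that of a closed ε-pinched Einstein manifold.*

*Proof.* For (a), $N$ and $M$ have the same characteristic numbers. For (b), take $M=\mathbb{CP}^2\times T^{n-4}$ and use Novikov's topological invariance of rational Pontryagin classes. For (c), take for $M$ the double of a regular neighbourhood of the complex in Euclidean space. ∎

**Method.** Ontaneda smooths singularities of a fixed size over long distances. We instead make the singularities small. Section 3 replaces $M$ by an almost flat complex of parallelotopes. Section 4 replaces each parallelotope by a large arithmetic hyperbolic manifold with the same corners. Section 5 smooths the result at unit scale. The Ricci error is then small and thinly supported, and the perturbation theorem of Section 2 removes it.

Fix an embedding $M\subset\mathbb R^m$. Constants $C$ and $O(\cdot)$ depend only on $n$ and $m$ (in Section 2, only on $n$ and $A$). The number $\delta>0$ is always sufficiently small.

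## 2. A perturbation theorem

Call $(N,g)$ *δ-hyperbolic* if every point is the centre of a chart, defined on a unit ball of $\mathbb H^n$, in which $g$ is within $\delta$ of the hyperbolic metric in $C^5$. Write $\tilde N$ for the universal cover.

**Theorem 3.** *Given $n\ge3$ and $A\ge1$, there are $\delta_0,C>0$ with the following property. Let $(N^n,g)$ be closed, connected and δ-hyperbolic, with $\delta\le\delta_0$. Let $Z\subset\tilde N$ be the 1-neighbourhood of the support of $\mathrm{Ric}+(n-1)g$. Suppose that, for some $R\ge100$,*
$$\operatorname{vol}N\le e^{AR},\qquad \operatorname{vol}(Z\cap B(x,r))\le Ae^{(n-3/2)r}\quad(x\in\tilde N,\ r\le R).$$
*Then $N$ has a smooth Einstein metric within $C\delta$ of $g$ in $C^2$.*

Let $\mathcal L=\Delta_L+2(n-1)$, where $\Delta_L$ is the Lichnerowicz Laplacian on symmetric 2-tensors. Part (a) below is Koiso's estimate [K]. Part (b) uses the method of Donnelly and Xavier [DX], as in Lee [L].

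**Lemma 4.**

* *(a) $\mathcal L\ge\frac12$ on $L^2(N)$.*
* *(b) $\mathcal L\ge\mu:=\frac{(n-1)^2}4-C\delta$ on $L^2(\tilde N)$.*
* *(c) If $2\le p<\infty$ and $\delta\le\delta(n,p)$, then $\mathcal L^{-1}$ has norm at most $C(n,p)$ on $L^p(N)$.*

*Proof.* We have $\mathcal Lh=\nabla^*\nabla h-2h+2(\operatorname{tr}h)g+O(\delta)|h|$. For compactly supported $h$ put
$$D(h)=\int \tfrac12|\nabla_ih_{jk}-\nabla_jh_{ik}|^2+|\nabla_ih_{ik}|^2 .$$
Commuting derivatives gives $D(h)=\|\nabla h\|^2-n\|h\|^2+\|\operatorname{tr}h\|^2+O(\delta)\|h\|^2$. Hence
$$\langle\mathcal Lh,h\rangle\ge D(h)+(n-2-C\delta)\|h\|^2,$$
which proves (a).

On $\tilde N$, let $X=\nabla r$, where $r$ is the distance from a point very far from the support of $h$. Hessian comparison gives $\nabla X=g-dr^2+O(\delta)$ on this support. Integration by parts gives
$$\int\tfrac12|h|^2\operatorname{div}X-\nabla_iX_j\,h_{ik}h_{jk}=\int X_j(\nabla_ih_{jk}-\nabla_jh_{ik})h_{ik}+X_jh_{jk}\nabla_ih_{ik}.$$
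The left side is at least $(\frac{n-3}2-C\delta)\|h\|^2$. On the right, the first term involves only $h(X^\perp,\cdot)$ and the second only $h(X,\cdot)$. So the right side is at most $D(h)^{1/2}\|h\|$. Since $\frac{(n-3)^2}4+n-2=\frac{(n-1)^2}4$, this proves (b).

For $w=e^{-t\,d(x,\cdot)}$, applying (b) to $wh$ gives Agmon's inequality
$$\langle\mathcal Lh,w^2h\rangle\ge(\mu-t^2)\|wh\|^2.\tag{1}$$

For (c), fix $t>\frac{n-1}2$ with $t^2-\frac{(n-1)^2}4<\frac1{4p}$. For small $\delta$ we have $t^2-\mu<\frac1{2p}$, and $\|w\|_{L^2(\tilde N)}\le C(n,p)$ by volume comparison. Lift $h_s=e^{-s\mathcal L}h_0$ from $N$ to $\tilde N$. By (1),
$$\|wh_s\|_{L^2}\le C(n,p)\,e^{s/2p}\|h_0\|_\infty .$$
The point $x$ is arbitrary. Interior parabolic estimates, and the maximum principle for $s\le1$, therefore give $\|e^{-s\mathcal L}\|_{L^\infty\to L^\infty}\le C(n,p)e^{s/2p}$. By (a) the norm on $L^2(N)$ is at most $e^{-s/2}$. By Riesz–Thorin interpolation the norm on $L^p(N)$ is at most $C(n,p)e^{-s/2p}$. Integrate over $s$. ∎

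*Proof of Theorem 3.* As in [FP, HJ] we use the Bianchi gauge. Put $\beta(h)=-\operatorname{div}_gh+\frac12d\operatorname{tr}_gh$ and
$$\Phi(h)=2\,\mathrm{Ric}(g+h)+2(n-1)(g+h)+\mathrm{Lie}_{\beta(h)^\sharp}(g+h)=\mathcal E+\mathcal Lh+Q(h),$$
where $\mathcal E=\Phi(0)$. A zero of $\Phi$ on $N$ which is small in $C^{2,1/2}$ is smooth by elliptic regularity. It gives an Einstein metric because $g+h$ has negative Ricci curvature [HJ, §2.1].

Let $[h]_k(y)$ be the $C^{k,1/2}$ norm of $h$ on $B(y,1)\subset\tilde N$. Then $[\mathcal E]_0\le C\delta\,1_Z$. For small $h,h'$ we have, pointwise,
$$[Q(h)-Q(h')]_0\le C([h]_2+[h']_2)\,[h-h']_2.\tag{2}$$
Put
$$\|h\|_{k;x,t}=\|e^{-t\,d(x,\cdot)}[h]_k\|_{L^2(\tilde N)},\qquad a=\tfrac{n-1}2-\tfrac15,\quad b=\tfrac{n-1}2-\tfrac1{10},\quad p=40A.$$
The $C^{k,1/2}$ norm on $B(y,2)$ is at most $C\|[h]_k\|_{L^2(B(y,3))}$. In particular $[h]_k(x)\le C\|h\|_{k;x,t}$ for $0\le t\le b$. Combining (1) and Lemma 4(c) with interior Schauder estimates gives
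$$\|\mathcal L^{-1}u\|_{2;x,t}\le C\|u\|_{0;x,t}\quad(0\le t\le b),\qquad \|[\mathcal L^{-1}u]_2\|_{L^p(N)}\le C\|[u]_0\|_{L^p(N)},\tag{3}$$
for $u\in L^2(\tilde N)$ and for $u$ on $N$ respectively.

*Step 1: local solutions.* Let $\mathcal E_x$ be $\mathcal E$ times a cutoff function of $d(x,\cdot)$, with bounded derivative, equal to 1 on $B(x,R/4)$ and 0 outside $B(x,R/2)$. The 1-neighbourhood of its support lies in $Z\cap B(x,R)$. It therefore satisfies the assumed growth bound for all centres and *all* radii. As $2a>n-\frac32$, we get $\sup_y\|\mathcal E_x\|_{0;y,a}\le C\delta$.

Iterate $h\mapsto-\mathcal L^{-1}(\mathcal E_x+Q(h))$, starting at 0. By (2) and (3), the iterates satisfy $\sup_y\|h\|_{2;y,a}\le C\delta$, and they converge in all the norms $\|\cdot\|_{2;y,t}$ with $0\le t\le b$. The limit $h_x$ satisfies $[h_x]_2\le C\delta$ and $\Phi(h_x)=\mathcal E-\mathcal E_x$. The construction commutes with deck transformations.

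*Step 2: patching.* If $d(x,x')\le2$, then $\mathcal E_x-\mathcal E_{x'}$ vanishes on $B(x,R/4-2)$. Subtracting the two equations and absorbing the term (2) gives
$$\|h_x-h_{x'}\|_{2;x,b}\le C\|\mathcal E_x-\mathcal E_{x'}\|_{0;x,b}\le C\delta e^{-(b-a)R/4}=C\delta e^{-R/40}.$$
Take a deck-invariant partition of unity $\{\omega_i\}$ subordinate to balls $B(x_i,\frac12)$, with bounded multiplicity and derivatives. Then $h=\sum\omega_ih_{x_i}$ descends to $N$, and $[h]_2\le C\delta$. Comparing $h$ with $h_x$ on $B(x,1)$ gives $[\Phi(h)]_0\le C\delta e^{-R/40}$ everywhere.

*Step 3: the exact solution.* By the volume bound and the choice of $p$, we have $\|[\Phi(h)]_0\|_{L^p(N)}\le C\delta$. The norm $\|[h']_2\|_{L^p(N)}$ controls $\sup[h']_2$. So by (2) and (3), the map
$$h'\mapsto-\mathcal L^{-1}\big(\Phi(h)+Q(h+h')-Q(h)\big)$$
is a contraction of a ball of radius $C\delta$ in this norm. Its fixed point satisfies $\Phi(h+h')=0$. ∎

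## 3. Almost flat complexes of parallelotopes

Give $V=\mathbb R^m\oplus\mathbb R^2$ the Lorentzian form
$$\langle(v,\alpha,\beta),(v',\alpha',\beta')\rangle=v\cdot v'+\alpha\beta'+\alpha'\beta .$$
Slopes of graphs in $V$ are measured in the standard Euclidean norm.

We consider finite cube complexes in which each cube is identified with $[0,1]^I$, compatibly with faces. Here $I$, the *type* of the cube, is a subset of a fixed index set. Given a vector $v_a\in V$ for each index $a$, the rule $\partial_a\mapsto v_a$ maps every tangent cone of the complex to $V$.

**Proposition 5.** *There are such a complex $K$, which is a closed connected PL $n$-manifold, vectors $v_a\in\mathbb Z^{m+2}$, a degree one map $\kappa:K\to M$ preserving orientation characters, and a continuous family $\Lambda_y\in O(V)$, $y\in K$, with the following properties.*

* *Each $y\in K$ lies in at most $C$ cubes.*
* *The tangent cone at $y$ maps injectively onto a cone $K_y\subset V$.*
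* *$\Lambda_yK_y$ is the graph of a positively homogeneous piecewise linear map $T_{\kappa(y)}M\to(T_{\kappa(y)}M)^\perp$ with slopes $O(\delta)$.*

The complex will be dual to an arrangement of hypersurfaces, as in de Bruijn's construction of rhombus tilings.

*Proof.* Put $\rho_j=\delta^{2(n+1-j)}$ for $0\le j\le n$, and $\eta=\rho_0^3$. We replace $M$ by its dilate $\lambda M$, where $\lambda$ is very large and is chosen last.

**Step 1: the arrangement.** Take a maximal 1-separated net in $M$. Choose $n+1$ *centres* in the unit ball of $M$ about each net point, and for each centre $c$ choose an offset $t_c\in[0,\eta)$. The indices are the pairs $a=(c,t)$ with $t\in(t_c+\eta\mathbb Z)\cap[-1,25]$. The *wall* $a$ is the zero set of
$$u_a(x,s)=|x-c|^2+s-t\qquad\text{on }M\times\mathbb R .$$

At each net point, orthogonal projection to the tangent space gives a chart of radius $n+30$. The *centres of the chart* are those attached to net points within distance $n+20$. Using the projections of $x$ and $c$ in the formula for $u_a$ gives the *flat model* of the chart. The flat functions differ from the true ones by $O(1/\lambda)$ in $C^1$. They are *affine* in the coordinates $(x,z)$, where $z=|x|^2+s$.

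We can arrange that every flat model satisfies the following for $|x|\le n+10$ and $|s|\le1$, with $\theta=\theta(n)>0$ and $\zeta=\zeta(n,\eta)\in(0,\eta/2)$.

* (G1) Any $n+1$ centres span a simplex of volume at least $\theta$.
* (G2) If $x$ is within $r\le\theta$ of each member of a family of hyperplanes spanned by centres, then their intersection is nonempty and within $r/\theta$ of $x$.
* (G3) At each point, $|u_a|\le\zeta$ for at most $n+1$ indices.

To see this, choose the centres and offsets independently and uniformly at random. Almost every configuration in a chart satisfies (G1) and (G2) for some $\theta$, and (G3) for some $\zeta$. The parameters of a chart are bounded in number, range and joint density, independently of $\lambda$. So the probability of failure in a chart is uniformly small when $\theta$ and $\zeta$ are small. Each chart shares parameters with at most $C$ others. The Lovász local lemma gives a choice that works in all charts.

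Interpolate linearly between the true and flat functions. At each time and point, at most $n+1$ of them have absolute value $\le\zeta/2$. These have distinct centres, so their differentials are uniformly independent by (G1). A partition of unity then gives a time-dependent vector field of size $O(1/\lambda)$ whose flow follows all the moving walls. This flow identifies the true and flat arrangements over $|x|\le n+8$, $|s|\le\frac12$.

We use only the part of the arrangement meeting $|s|\le\frac14$. In a flat model its chambers are simple convex polytopes in the coordinates $(x,z)$. They have at most $C$ facets, since each centre contributes at most two. They have diameter $O(\eta)$, by (G1) applied to the centres at a nearest net point.

**Step 2: colouring the vertices.** In a chart, let $\Pi$ be an intersection of hyperplanes spanned by centres, of codimension $j$. We allow $\Pi=\mathbb R^n$. If $D_\Pi=\Pi\cap\bar B(0,j+2)$ is nonempty, put
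$$b_\Pi(x,s)=\min_{y\in D_\Pi}\big(|x-y|^2+s\big).$$
Call a vertex of the arrangement *low* if its position in some flat model satisfies $b_\Pi<\rho_j^2$ for some such $\Pi$. Otherwise call it *high*. Vertices with $s\le\rho_0^2/2$ are low, and those with $s\ge2\rho_n^2$ are high. A face is *mixed* if it has vertices of both colours.

An edge lies on $n$ walls. In a chart, their centres span a hyperplane $H\subset\mathbb R^n$.

*Claim. Let $(x_*,s_*)$ be within $O(\eta)$ of a mixed edge, in any flat model. Then*
$$\rho_0/2\le\sqrt{s_*}\le2\delta\,d(x_*,H),\tag{4}$$
*and $|x-x_*|^2+s$ is strictly larger at the high end of the edge than at the low end.*

Let $(x,s)$ be the low end and $(x',s')$ the high end. Since $s'\ge\rho_0^2/2-O(1/\lambda)$, the first inequality of (4) holds, and $s>0$. The affine function
$$\Delta(y)=|x'-y|^2+s'-|x-y|^2-s$$
vanishes at the $n$ centres, hence on $H$.

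First use a chart and a $\Pi$ for which $b_\Pi(x,s)<\rho_j^2$. Then $d(x,D_\Pi)<\rho_j$ and $\sqrt s<\rho_j$. Let $y\in D_\Pi$ be nearest to $x$. As $b_\Pi(x',s')\ge\rho_j^2$, we have $\Delta(y)>0$. In particular $\Pi\not\subset H$.

Suppose that $d(x,H)\le\rho_j/\delta$. By (G2), $\Pi'=\Pi\cap H$ is nonempty, so it has codimension $j+1$. It has a point within $\rho_j/(\theta\delta)$ of $x$, and this point lies in $D_{\Pi'}$. Thus
$$b_{\Pi'}(x',s')\le C\rho_j^2/\delta^2<\rho_{j+1}^2,$$
although $(x',s')$ is high. This contradiction shows that $d(x,H)>\rho_j/\delta$, and (4) follows. It also follows that $y$, $x_*$ and $\bar x=(x+x')/2$ lie on the same side of $H$. Hence $\Delta(x_*)>0$ and $s'-s=\Delta(\bar x)>0$.

A change of chart alters heights and distances by $O(1/\lambda)$, so (4) persists. By (G3) the edge has length at least $\zeta/C$, so
$$s'-s=2|x'-x|\,d(\bar x,H)\ge\rho_0\zeta/C .$$
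For large $\lambda$ we therefore have $\Delta(\bar x)=s'-s>0$ in every chart. By (4), also $\Delta(x_*)>0$. This proves the claim.

**Step 3: the complex.** The cell dual to a face lying on the set $I$ of walls is a cube $[0,1]^I$. Its vertices are the adjacent chambers, with $a$-th coordinate 1 where $u_a>0$. Let $K\subset M\times\mathbb R$ be the union of the cubes dual to mixed faces. It is the interface between the cubes dual to low vertices and those dual to high vertices.

Let $P$ be a mixed chamber, that is, a vertex of $K$. In a flat model choose $(x_*,s_*)\in P$, and take $x_*$ as the origin in defining $z$. By the claim, $z$ increases strictly from low to high along every mixed edge of $P$. So a face on which $z$ is constant has only one colour. Following monotone edge paths shows that a mixed face has a high top and a low bottom.

Fix a linear function $\xi$. As $t$ increases from $-\infty$ to $\infty$, the face of $P$ minimizing $\xi+tz$ runs through a chain
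$$P_0\subset Q_1\supset P_1\subset\dots\subset Q_l\supset P_l .$$
Here $P_{i-1}$ and $P_i$ are the top and bottom of $Q_i$, while $P_0$ and $P_l$ are the top and bottom of $P$. (Project $P$ to the plane by $(\xi,z)$ to see this.) The colours of the $P_i$ begin high, end low, and never return from low to high. So exactly one $Q_i$ is mixed, and it occurs for exactly one $t$.

Thus the union of the normal cones of the mixed faces meets every line parallel to $dz$ exactly once. Modulo $dz$ we have $du_a=-2(c-x_*)\cdot dx$. Therefore
$$\partial_a\mapsto c-x_*\tag{5}$$
maps the tangent cone of $K$ at $P$ homeomorphically onto $\mathbb R^n$. So $K$ is a closed PL manifold, with at most $C$ cubes at each point.

Each component of $K$ separates $M\times\mathbb R$, since every loop can be pushed off it. Their union separates the two ends, so by mod 2 intersection with a vertical line one component does. Keep only this component. It is two-sided and cobounds a compact region with $M\times\{-1\}$. So its projection $\kappa$ to $M$ preserves orientation characters and has degree one.

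**Step 4: the vectors.** For $a=(c,t)$ put $v_a=\big(c,\,1,\,\frac12(t-|c|^2)\big)$. For $y=(x,s)\in K$ define an isometry of $V$ by
$$\Lambda_y(v,\alpha,\beta)=\Big(v-\alpha x,\ \sqrt s\,\alpha,\ \big(\beta+v\cdot x-\tfrac12\alpha|x|^2\big)/\sqrt s\Big).$$
Suppose $y$ lies in an $n$-cube of type $I$, and $a\in I$. Then $u_a(y)=O(\eta)$, so
$$\Lambda_yv_a=\Big(c-x,\ \sqrt s,\ \frac{s+O(\eta)}{2\sqrt s}\Big).$$
The component normal to $T_xM$ is $O(\sqrt s)$. After an isometric identification of $T_xM$ with $\mathbb R^n$, the tangential component is within $O(\eta)$ of the vector (5), taken at a vertex of the smallest cube containing $y$. By (G1) and (4), the matrix of the vectors (5), $a\in I$, has least singular value at least
$$d(x_*,H)/C\ge\sqrt s/(C\delta),$$
which is much larger than $\eta$. So the slopes are $O(\delta)$.

Moreover, every cone stays nondegenerate as we move linearly from the vectors (5) to these tangential components. A complete simplicial fan remains one under such a deformation, since the orientations of its cones and the degree are unchanged. This gives the graph property at $y$.

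These estimates survive a sufficiently small perturbation of the finitely many $v_a$. Make them rational and clear denominators. ∎

## 4. Hyperbolizing parallelotopes

Charney and Davis [CD] hyperbolize a cube by cutting an arithmetic manifold along orthogonal hypersurfaces. We need many different angles, with matching faces, and we obtain them adelically.

Fix $K$. Constants $C_K$ may depend on $K$ and the $v_a$. Let $q$ be a sufficiently large integer divisible by 240 and by the Gram determinant of $(v_a)_{a\in I}$ for every type $I$. These determinants are positive by Proposition 5.

Let $k=\mathbb Q(\sqrt2)\subset\mathbb R$, with Galois conjugation $\sigma$, integers $\mathcal O$ and finite adeles $\mathbb A$. Let $W=ke_0\perp k^{m+2}$, where $\langle e_0,e_0\rangle=-\sqrt2$ and $k^{m+2}$ carries the form of $V$. For each type $I$ put
$$L_I=\mathcal Oe_0\oplus\bigoplus_{a\in I}\mathcal Ov_a,\qquad W_I=kL_I,\qquad G_I=SO(W_I).$$
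We let $G_I$ act trivially on $W_I^\perp$. The space $W_I$ has signature $(|I|,1)$. Its conjugate is positive definite, so $W_I$ is anisotropic. Let $\mathbb H_I$ be the sheet of $\langle x,x\rangle=-1$ in $W_I\otimes_k\mathbb R$ on the side of $e_0$.

Hats denote profinite completions and $\#$ denotes dual lattices. Identify $v\otimes w$ with the map $x\mapsto\langle w,x\rangle v$, and put
$$U_I=\{u\in G_I(\mathbb A):u-1\in q\,\hat L_I\otimes\hat L_I\}.$$
The condition is equivalent to $(u-1)\hat L_I^\#\subset q\hat L_I$. This is a compact open subgroup, and $U_I\cap G_J(\mathbb A)=U_J$ for $J\subset I$. At a prime $\mathfrak p\nmid q$ the lattice is unimodular and the local factor of $U_I$ is $SO(L_{I,\mathfrak p})$.

Using the spinor norm and the Hilbert symbol, define the character
$$\chi(\tau)=\prod_{\mathfrak p}(\operatorname{spin}\tau_{\mathfrak p},-1)_{\mathfrak p},\qquad \tau\in G_I(\mathbb A).$$
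It is trivial on $U_I$. Indeed, at $\mathfrak p\nmid q$ the spinor norm is a unit [OM, 92:5]. At $\mathfrak p\mid q$ it equals $\det\frac{1+u}2$ [Z], which is $1$ modulo $q/2$ and hence a square. By Hilbert reciprocity, $\gamma\in G_I(k)$ preserves $\mathbb H_I$ if and only if $\chi(\gamma)=1$. Write $+$ for the kernel of $\chi$, and define
$$Y_I=G_I(k)^+\backslash\big(\mathbb H_I\times G_I(\mathbb A)^+/U_I\big).$$
This space may be disconnected. Note that $Y_\emptyset$ is a single point.

**Lemma 6.** *$Y_I$ is a closed hyperbolic manifold with injectivity radius at least $\frac12\log q$ and volume at most $C_Kq^{8(n+1)^2}$.*

*Proof.* Suppose $\gamma\in G_I(k)^+\cap\tau U_I\tau^{-1}$ moves some point by at most $\log q$. Then $\operatorname{tr}(\gamma-1)$ lies in $q\mathcal O$, is $O(q)$, and has conjugate $O(1)$. Nonzero elements of $q\mathcal O$ have norm at least $q^2$ in absolute value, so this trace vanishes. As $\gamma^\sigma$ is a Euclidean rotation, $\gamma=1$.

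Put $r=|I|+1$. Given $(x,\tau)$, consider the $\mathbb Z$-lattice $W_I\cap\tau\hat L_I$, of rank $2r$, with the Euclidean norm
$$\|w\|^2=\langle w,w\rangle+2\langle w,x\rangle^2+\langle w,w\rangle^\sigma .$$
Its covolume is independent of $x$, $\tau$ and $q$. Its nonzero vectors have norm at least 1, because $\langle w,w\rangle\in\mathcal O\setminus\{0\}$. By Minkowski's theorem it has a basis $(w_i)$ with $\|w_i\|\le C_K$. Record the matrix $\langle w_i,w_j\rangle$ and the classes of the $\tau^{-1}w_i$ modulo $q^2\hat L_I$. There are at most $C_Kq^{8r^2}$ possible records.

Suppose $(x',\tau')$ has the same record. Then $w_i\mapsto w_i'$ defines a map $\gamma$ which preserves the $k$-valued form, and is therefore $k$-linear. The element $\tau'^{-1}\gamma\tau$ is the identity on $\hat L_I/q^2\hat L_I$. So $\det\gamma=1$, and since $qL_I^\#\subset L_I$, this element lies in $U_I$. Hence $\gamma\in G_I(k)^+$. Finally $|\langle\gamma x,w_i'\rangle|=|\langle x,w_i\rangle|\le C_K$, which gives $d(\gamma x,x')\le C_K$. So $Y_I$ is covered by $C_Kq^{8r^2}$ closed balls of radius $C_K$. ∎

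Let $(\nu_a^I)_{a\in I}$ be the basis of $\operatorname{span}(v_a)_{a\in I}$ dual to $(v_a)$. We usually omit the superscript.

**Lemma 7.** *Let $S\subset I$. Suppose the vectors $\nu'_a\in\nu_a+q\hat L_I$, $a\in S$, have the same Gram matrix as the $\nu_a$. Then some $u\in U_I$ satisfies $u\nu_a=\nu_a'$ for all $a\in S$.*

*Proof.* First take one vector $\nu=\nu_a$, and work at one prime $\mathfrak p$.

If $\mathfrak p\mid q$, put $w=\nu'-\nu$ and
$$T=\frac{w\otimes v_a-v_a\otimes w}{\langle v_a,\nu+\nu'\rangle}.$$
The denominator is twice a unit. The map $T$ is skew, and $T(\nu+\nu')=w$. So $u=(1-T)^{-1}(1+T)$ is a rotation taking $\nu$ to $\nu'$, and $u-1=2(1-T)^{-1}T$ lies in $qL_{I,\mathfrak p}\otimes L_{I,\mathfrak p}$.

If $\mathfrak p\nmid q$, then $\langle\nu,\nu\rangle$ is a unit, being a ratio of two of our Gram determinants. So one of $\nu\mp\nu'$ has unit norm. Write $r_w$ for the reflection in $w$. Then $r_{\nu-\nu'}r_{e_0}$ or $r_{\nu'}r_{\nu+\nu'}$, respectively, does the job.

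For several vectors, we may now assume that $\nu_a'=\nu_a$ for one index $a$. For the other indices $b$ we then have $\nu_b'-\nu_b\in q\hat L_I\cap\nu_a^\perp=q\hat L_{I\setminus a}$. The projection of $\nu_b^I$ to $W_{I\setminus a}$ is $\nu_b^{I\setminus a}$. Apply induction to the projections, inside $U_{I\setminus a}$. ∎

A *wall vector of type $a$* for $\tau$ is a vector $\nu\in W_I$ with
$$\langle\nu,\nu\rangle=\langle\nu_a,\nu_a\rangle,\qquad \tau^{-1}\nu\in\nu_a+q\hat L_I .$$
This notion depends only on $\tau U_I$ and is $G_I(k)$-equivariant. The hyperplanes $\nu^\perp$ define the *wall of type $a$* in $Y_I$. Say that $\nu$ is *near $x$* if $\nu^\perp$ meets $B(x,\frac12\log q)$.

**Lemma 8.**

* *(a) Wall vectors $\nu,\nu'$ of types $a,b$ near the same point satisfy $\langle\nu,\nu'\rangle=\langle\nu_a,\nu_b\rangle$. If $a=b$ they are equal. So the walls are embedded, cooriented and mutually transverse.*
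* *(b) For $J\subset I$, the natural map $Y_J\to Y_I$ is an embedding onto the intersection of the walls with types in $S=I\setminus J$.*
* *(c) Let $x\in\mathbb H_J$, $\tau\in G_J(\mathbb A)^+$ and $b\in J$. The map $\nu\mapsto\nu+\nu_b^I-\nu_b^J$ takes wall vectors of type $b$ in $W_J$ to wall vectors of type $b$ in $W_I$, and preserves $\langle x,\cdot\rangle$. Its image contains all those near $x$.*

*Proof.* (a) The number $\langle\nu,\nu'\rangle-\langle\nu_a,\nu_b\rangle$ lies in $q\mathcal O$. Its absolute value is at most $C_Kq$, and that of its conjugate is at most $C_K$. So it is zero. If $a=b$, then $\nu-\nu'$ is isotropic, hence zero.

(b) The image lies in the intersection, since the $\nu_a$, $a\in S$, are wall vectors for every $\tau\in G_J(\mathbb A)^+$.

Conversely, let $x$ be orthogonal to wall vectors $\nu_a'$, $a\in S$, for $\tau$. By (a) and Witt's theorem, some isometry $\gamma$ of $W_I$ takes each $\nu_a'$ to $\nu_a$. Composing with $r_{e_0}$ if necessary, we may assume $\det\gamma=1$. Lemma 7 gives $u\in U_I$ with $u\nu_a=\tau^{-1}\nu_a'$. Then $\gamma\tau u$ fixes these $\nu_a$, so it lies in $G_J(\mathbb A)$. If $J=\emptyset$, this forces $\chi(\gamma)=1$. Otherwise we arrange $\chi(\gamma)=1$ by composing, if necessary, with $r_{e_0}r_{v_b}$ for some $b\in J$. Thus $[x,\tau]=[\gamma x,\gamma\tau u]$ comes from $Y_J$.

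For injectivity, suppose $(x,\tau)$ and $(\gamma x,\gamma\tau u)$ both lie in $\mathbb H_J\times G_J(\mathbb A)^+$. For $a\in S$, both $\nu_a$ and $\gamma\nu_a$ are wall vectors for $\gamma\tau u$ orthogonal to $\gamma x$. They are equal by (a). So $\gamma\in G_J(k)^+$ and $u\in U_J$.

(c) The vector $\nu_b^I-\nu_b^J$ is orthogonal to $W_J$ and fixed by $\tau$, which gives the first statement. If $\nu'$ has type $b$ and is near $x$, then (a) shows that $\nu'-\nu_b^I$ is orthogonal to all $\nu_a$, $a\in S$. So it lies in $W_J$, and $\nu'-\nu_b^I+\nu_b^J$ is a wall vector there. ∎

Let $X_I$ be $Y_I$ cut open along all its walls. Define a map $Y_I\to(\mathbb R/\mathbb Z)^I$ as follows. Its $a$-th coordinate is $\langle x,\nu\rangle$ if some wall vector $\nu$ of type $a$ has $|\langle x,\nu\rangle|\le\frac12$, and is $\frac12$ otherwise. Cutting gives a map $X_I\to[0,1]^I$. By Lemma 8, the preimage of each face of type $J$ is canonically $X_J$, compatibly with these maps.

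Replace every cube of $K$ of type $I$ by $X_I$. We obtain a piecewise hyperbolic space with a map $F$ to $K$. Each vertex of $K$ has exactly one preimage, and $F$ is a homeomorphism over a neighbourhood of it. Each $X_{\{a\}}$ is a compact 1-manifold with two boundary points, so these points are joined by an arc. Hence all vertex preimages lie in one component. Call it $N_0$, with metric $g_0$. Let $\Sigma\subset N_0$ be the preimage of the $(n-1)$-skeleton.

The groups $G_I(k)^+$ act compatibly on $W_{\mathbb R}=W\otimes_k\mathbb R$. They define a flat bundle $\mathcal F$ over $N_0$ with a parallel form and a tautological section $x$. At a point over an open cube of type $J$, use $G_J(\mathbb R)$ to move $x$ to the ray $\mathbb R_+e_0$. The section then identifies a neighbourhood of the point with a neighbourhood of the apex in the hyperbolic cone
$$\mathcal K_y=\{x\in\mathbb R_+e_0+K_y:\langle x,x\rangle=-1\},$$
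where $y$ is the image of the point under $F$. This cone is a union of at most $C$ convex hyperbolic *sectors*, one for each $n$-cube containing $y$. In particular $N_0$ is a closed topological manifold.

Put $R=3^{-n-2}\log q$.

**Lemma 9.** *Every ball of radius $2R$ in $N_0$ lies in a ball which is identified in this way with a ball about the apex of some $\mathcal K_y$.*

*Proof.* Let $p$ lie in the interior of a face $X_J$, and let $2R\le r\le\frac12\log q$. Suppose no wall of $Y_J$ is within $r+C_K$ of $p$. The distance $d$ from $x$ to $\nu^\perp$ satisfies $\sinh d=|\langle x,\nu\rangle|/\langle\nu,\nu\rangle^{1/2}$. So by Lemmas 6 and 8, the $r$-ball about $p$ in each $Y_I\supset Y_J$ is embedded and meets only the wall hyperplanes through $p$. Then $B(p,r)\subset N_0$ is a cone ball.

Otherwise, move $p$ by at most $r+C_K$ into a proper face, and replace $r$ by $3r$. The new ball contains the old one. Starting from $r=2R$, this process stops after at most $n$ moves. ∎

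## 5. Smoothing

Fix $o\in\mathbb H^n$. On bounded subsets of $\mathbb H^n$ we take differences and convex combinations in the Klein model. The *Lipschitz norm* of a map is its supremum plus its Lipschitz constant.

**Lemma 10.** *For each $p\in N_0$ there is an open embedding $\phi_p:B(p,100)\to\mathbb H^n$ with $\phi_p(p)=o$ and image containing $B(o,99)$. It is smooth on sectors and changes lengths by a factor $1+O(\delta)$.*

*If $d(p,p')\le50$, there is an isometry $\gamma_{pp'}$ such that $\phi_p-\gamma_{pp'}\phi_{p'}$ has Lipschitz norm $O(\delta)$ on $B(p,40)$. If $B(p,100)$ misses $\Sigma$, then $\phi_p$ is an isometry and this difference is zero.*

*Proof.* Choose a sector containing $p$. Let $\phi_p$ be the orthogonal projection of the section $x$ to the linear span of that sector, rescaled to lie on the hyperboloid. This definition uses only the flat bundle $\mathcal F$. By Lemma 9 we may estimate it in a cone $\mathcal K_y$.

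By Proposition 5, after an isometry of $V$ the cone $K_y$ is the graph of a homogeneous piecewise linear map $\varphi$ on $\mathbb R^n$, with slopes $O(\delta)$, which vanishes on the chosen sector. We may assume that $p=(\cosh r,\sinh r,0,\dots,0)\in\mathbb R^{n,1}$. Apply the boost of $\mathbb R^{n,1}$ taking $p$ to $o$, extended by the identity on the orthogonal complement. Then $\mathbb Re_0+K_y$ becomes the graph of
$$\tilde\varphi(x_0,x_1,x')=\varphi(\ell,x'),\qquad \ell=x_0\sinh r+x_1\cosh r .$$

We claim that $\tilde\varphi$ has slopes $O(\delta)$ over $B(o,200)\subset\mathbb H^n$. This is clear for $r\le201$. For $r>201$ we have $\ell\ge(\cosh r)/C$ on this ball. Since $\varphi(\ell,0)=0$, we have $\varphi(\ell,x')=O(\delta)$. Euler's identity gives
$$\ell\,\partial_\ell\varphi=\varphi-x'\cdot\partial_{x'}\varphi=O(\delta),$$
which proves the claim.

The claim gives the assertions about $\phi_p$. The span used to define $\phi_{p'}$ is the graph of one linear piece of $\tilde\varphi$. So the two spans, and the orthogonal projections onto them, are $O(\delta)$-close. Take for $\gamma_{pp'}$ a linear isometry between the spans which is $O(\delta)$-close to the identity, and equal to it when the spans coincide. ∎

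**Lemma 11.** *$N_0$ has a smooth structure $N$ and a $C\delta$-hyperbolic metric $g$ which is $(1+C\delta)$-bi-Lipschitz to $g_0$. The two metrics agree at distance greater than 200 from $\Sigma$.*

*Proof.* We correct the charts inductively, in the manner of Cheeger's finiteness argument. Take a maximal 1-separated net. Colour it with colours $1,\dots,D$, where $D\le C$, so that points of the same colour are more than 50 apart. Put $B_i=B(o,5-2i/D)$.

For net points $p$, in order of colour, we construct maps $\psi_p$ on $B(p,10)$ which are $O(\delta)$-close to $\phi_p$ in Lipschitz norm. Such a map restricts to a homeomorphism $\psi_p^{-1}B_i\to B_i$. The inductive statement is the following: for $p,p'$ of colours at most $i$, the transition map $\psi_p\psi_{p'}^{-1}$ of the overlap $\psi_p^{-1}B_i\cap\psi_{p'}^{-1}B_i$ is smooth and $O(\delta)$-close to $\gamma_{pp'}$ in $C^6$.

Let $p$ have colour $i$. Take a cutoff $\omega$ equal to 1 on $B_i$ and compactly supported in $B_{i-1}$. For $p'$ of smaller colour put $w_{p'}=\omega\circ\psi_{p'}$, extended by zero. Put $w_0=\prod(1-w_{p'})$ and
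$$\psi_p=\frac{w_0\phi_p+\sum w_{p'}\,\gamma_{pp'}\psi_{p'}}{w_0+\sum w_{p'}} .$$
The denominator is at least 1, and at most $C$ terms occur. So $\psi_p$ is $O(\delta)$-close to $\phi_p$ in Lipschitz norm.

On $\psi_{p'}^{-1}B_i$ we have $w_0=0$. There, by induction, all remaining weights and maps are smooth functions of $\psi_{p'}$, bounded in $C^6$. By Lemma 10, $\gamma_{pp''}\gamma_{p''p'}=\gamma_{pp'}+O(\delta)$. So the maps being averaged are all $O(\delta)$-close to $\gamma_{pp'}$ in $C^6$. This proves the inductive statement. There are only $D\le C$ steps, so the constants stay bounded.

The maps $\psi_p$, restricted over $B_D=B(o,3)$, form a smooth atlas. Average the metrics $\psi_p^*g_{\mathbb H^n}$ using cutoffs supported in $B(o,3)$ and equal to 1 on $B(o,2)$. The result $g$ has the stated bounds. At points farther than 200 from $\Sigma$, induction gives $\psi_p=\phi_p$, and hence $g=g_0$. ∎

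**Lemma 12.** *For large $q$, $(N,g)$ satisfies the two volume hypotheses of Theorem 3, with $A$ depending only on $n$ and $m$.*

*Proof.* By Lemma 6, $\operatorname{vol}N\le q^{9(n+1)^2}$ once $q$ is large in terms of $K$. This is the first hypothesis.

The cone balls of Lemma 9 are contractible, so they lift to $\tilde N$. We can therefore check the second hypothesis in $\mathcal K_y$. Two points at distances $r_1,r_2$ from the apex are at distance $d$, where
$$\cosh d=\cosh(r_1-r_2)+\tfrac12\,l^2\sinh r_1\sinh r_2 .$$
Here $l$ is the distance between their unit directions in the length metric of $K_y$. The same formula holds within a single sector. By Proposition 5, the two values of $l$ have ratio $1+O(\delta)$. So the distance within a sector exceeds the distance in $\mathcal K_y$ by at most 1.

The set $\Sigma$ consists here of at most $C$ faces of sectors, each a convex subset of $\mathbb H^{n-1}$. The part of such a face within a $g_0$-ball of radius $r$ has hyperbolic diameter at most $2r+1$. By thinness of triangles it lies in a hyperbolic ball of radius $r+C$. So it is covered by $Ce^{(n-2)r}$ unit balls. By Lemma 11, for $r\le R$,
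$$\operatorname{vol}(Z\cap B_g(x,r))\le Ce^{(n-2)(1+C\delta)r}\le Ce^{(n-3/2)r}.\qquad∎$$

## 6. The tangent bundle and the proof of Theorem 1

**Lemma 13.** *$\mathcal F$ is trivial as a real vector bundle.*

*Proof.* This is the argument of Deligne and Sullivan [DS]. We use two known facts, both recorded in [CMP, §2].

* (Friedlander–Mislin.) Let $G$ be a Chevalley group scheme. Let $\mathcal O'\subset\mathbb C$ be a strict henselization of $\mathcal O$ at a prime of residue characteristic $p$. For each prime $\ell\ne p$, the map from $BG(\mathcal O')$ to the $\ell$-completed classifying space of the Lie group $G(\mathbb C)$ factors, up to homotopy, through $BG(\bar{\mathbb F}_p)$.
* (Sullivan.) A map from a finite complex to a simply connected complex of finite type is null-homotopic if its composite with every $\ell$-completion is.

Let $L=\mathcal Oe_0\oplus\mathcal O^{m+2}$. Every $U_I$ preserves $\hat L$ and acts trivially on $\hat L/q\hat L$. So $W\cap\tau\hat L$ is a parallel lattice in $\mathcal F$, and $\tau^{-1}$ trivializes it modulo $q$. Hence the monodromy at a vertex lies in $SO(L)$ and is trivial modulo 15.

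For $p=3$ and $p=5$ the form on $L\otimes\mathcal O'$ is unimodular, hence split, so its special orthogonal group is a Chevalley group. Every prime $\ell$ differs from 3 or from 5. The two facts show that the complex orthogonal bundle $\mathcal F\otimes\mathbb C$ is trivial.

Split $\mathcal F=\mathcal F_+\oplus\mathcal F_-$ into positive and negative subbundles. The reduction of $\mathcal F\otimes\mathbb C$ to the maximal compact subgroup is $\mathcal F_+\oplus i\mathcal F_-$. This bundle is therefore trivial, and it is isomorphic to $\mathcal F$. ∎

Define a vector bundle $E$ over $K$ by $E_y=\Lambda_y^{-1}(T_{\kappa(y)}M)^\perp\subset V$, with norm $|\Lambda_y\,\cdot\,|$. Then $\kappa^*TM\oplus E$ is trivial.

**Lemma 14.** $\mathcal F\cong\mathbb R\oplus TN\oplus F^*E$.

*Proof.* Let $V_I\subset V$ be the span of the $v_a$, $a\in I$. Over a top-dimensional piece $X$ of type $I$ we have $\mathcal F=\mathbb Rx\oplus TX\oplus V_I^\perp$. The charts $\psi_p$ are smooth on sectors, so they identify $TN|_X$ with $TX$. Over $X$ define
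$$\Theta_X:\mathbb R\oplus TN\oplus F^*E\to\mathcal F,\qquad \Theta_X(t,w,\xi)=tx+w+\operatorname{pr}_{V_I^\perp}\xi .$$

We compare these maps at a point $p$ lying in several pieces. Use the cone $\mathcal K_y$ with apex $p$, where $y=F(p)$, and the norm $|\Lambda_y\,\cdot\,|$ on $V$. Then $T_pX=V_I$, and all these spaces are $O(\delta)$-close to $E_y^\perp$. So $\operatorname{pr}_{V_I^\perp}\xi=\xi+O(\delta)|\xi|$.

By Lemma 10 and the construction of the atlas, the derivative at $p$ of a smooth chart is, on every sector, $O(\delta)$-close to $d\phi_p$ followed by one fixed isometry. Moreover $d\phi_p$ is the orthogonal projection onto one of the spaces $V_I$. So the identifications $T_pN\to V_I\subset V$ agree up to $O(\delta)$.

Thus each $\Theta_X$ is invertible, and $\Theta_X^{-1}\Theta_{X'}=1+O(\delta)$ at common points. Near each $p$, extend one of the values $\Theta_X(p)$ to a continuous bundle map. Patch these maps by a sufficiently fine partition of unity. The result $\Theta$ satisfies $\Theta_X^{-1}\Theta=1+O(\delta)$ on every $X$, so it is an isomorphism. ∎

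*Proof of Theorem 1.* The constants $C$ and $A$ of Lemmas 11 and 12 do not depend on $\delta$, $K$ or $q$. So we may choose $\delta$ small, then $K$ by Proposition 5, and then $q$ large.

Theorem 3 gives an Einstein metric on $N$ within $C\delta$ of $g$ in $C^2$. Its sectional curvatures are $-1+O(\delta)$, so after scaling by a factor $1+O(\delta)$ it is ε-pinched. By Lemma 9, loops of length less than $2R$ are null-homotopic. Since the curvature is negative, the injectivity radius is at least $R$, which exceeds $1/\varepsilon$ for large $q$. This proves (1).

Let $f$ be a smooth map homotopic to $\kappa\circ F$. By Lemmas 13 and 14, both $TN$ and $f^*TM$ are stable inverses of $F^*E$. This proves (2).

In particular $f$ preserves orientation characters. So does $\kappa$, and hence so does $F$. As $F$ is a homeomorphism over a neighbourhood of a vertex, it has degree one for a suitable choice of $[N]$. Thus $f_*[N]=[M]$. The identity $f_*([N]\cap f^*\alpha)=[M]\cap\alpha$ and Poincaré duality with local coefficients give the rest of (3). ∎
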